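\documentclass{amsart}
\usepackage{amssymb}

\def\bR{\mathbf{R}}
\def\bC{\mathbf{C}}
\def\bS{\mathbf{S}}
\def\bE{\mathbf{E}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\eps{\epsilon}
\def\hb{\hbar}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title[The quantum Lorentz gas]{Kinetic and diffusive limits of the quantum Lorentz gas, uniformly in the Planck constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
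We consider a quantum particle in $\bR^d$, $d\ge2$, among Poisson distributed hard spheres of radius $\eps$, with mean free path of order one. We prove that its averaged Wigner function follows a linear Boltzmann equation up to time $\eps^{-c}$, with an error $O(\eps^c)$ which is uniform in the Planck constant $\hb\in(0,\eps]$. The initial state can be pure or mixed, provided that its speed has a bounded probability density. The classical Lorentz equation, and on longer times the heat equation, follow as soon as $\hb/\eps\to0$, however slowly. This includes regimes in which the wave function stops following classical trajectories after the first collision.
\end{abstract}


\maketitle
\tableofcontents

\section{Introduction}\label{intro}

In 1905 Lorentz \cite{L} described the electrons of a metal as points bouncing on fixed hard spheres, and wrote down the linear Boltzmann equation for their distribution. Gallavotti \cite{G} derived this equation from Newton's laws when the spheres have radius $\eps\to0$ and their centres form a Poisson process of intensity $\eps^{1-d}$. His theorem was extended by Spohn \cite{S} and by Boldrighini, Bunimovich and Sinai \cite{BBS}. Lutsko and T\'oth \cite{LT} went beyond the kinetic time scale and obtained Brownian motion.

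Electrons obey the Schr\"odinger equation, which brings in a second small length, the wavelength $\hb$. The rigorous quantum theory has been developed for $\hb=\eps$. In that regime Eng and Erd\H os \cite{EE} derived a linear Boltzmann equation, on bounded time intervals, for obstacles described by a smooth and sufficiently small potential; see also Mikkelsen \cite{Mi}. For the related weak coupling limit, the kinetic equation is due to Erd\H os and Yau \cite{EY} and diffusion to Erd\H os, Salmhofer and Yau \cite{ESY}, with more recent approaches in \cite{H,BDH}.

Lorentz's own equation should hold when $\hb\ll\eps$. It can be obtained by letting $\hb\to0$ first and $\eps\to0$ afterwards, and Bal, Komorowski and Ryzhik \cite{BKR} made such a passage through the classical flow quantitative for weak smooth media. For the Lorentz gas this route is very restrictive. Each collision, together with the next free flight, magnifies uncertainties by a factor $1/\eps$. If $\hb=\eps^a$, a wave packet ceases to follow a trajectory after a number of collisions bounded in terms of $a$. On the other hand, the quantum derivations start from Duhamel expansions in the potential. The natural size of one collision in such an expansion is the crossing time divided by the Planck constant, namely $\eps/\hb$, and this diverges. To our knowledge, the range between the two theories has not been treated. It contains all the scalings $\hb=\eps^a$ with $a>1$.

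\vskip 0.5cm

The present paper gives one estimate covering the whole range $0<\hb\le\eps$, for hard spheres, in every dimension $d\ge2$. It has two consequences:

- the classical limit and the Boltzmann--Grad limit commute, along any path with $\hb/\eps\to0$;

- the particle diffuses on times which are a negative power of $\eps$, uniformly in $\hb$.

\vskip 0.5cm

The proof never compares the wave function with the trajectories of the billiard. We construct an approximate solution whose defect is large in $L^2$, but whose large part is located near the obstacles. In the energy identity this part is paired with the exact solution. Stationarity of the medium shows that the exact solution is rarely near an obstacle, and this compensates for the size of the defect, with no loss in $\hb$.

Several ingredients are borrowed. The approximate solution is a version of the multiple scattering series of Foldy \cite{F} and Twersky \cite{T}, with each obstacle glued in as in black box scattering theory \cite{SZ}. The use of an invariant state to get a priori bounds in a linear kinetic limit goes back to \cite{BLLS}. Discarding recollisions by comparison with a Markov flight process is the strategy of \cite{G,LT}, and the control of interferences by the geometry of paths appears in \cite{H}.

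The estimate is Theorem \ref{main} in Section \ref{results}. Its consequences are drawn in Sections \ref{classical} and \ref{diffusive}. The proofs occupy Sections \ref{proofmain}, \ref{proofapprox} and \ref{proofapriori}.

\section{Main result}\label{results}

Let $d\ge2$ and $0<\hb\le\eps\le1$. Let $\omega\subset\bR^d$ be a Poisson process of intensity $\rho:=\eps^{1-d}$, with expectation $\bE$. Set
$$
\Omega:=\bR^d\setminus\bigcup_{y\in\omega}\overline{B(y,\eps)},\qquad\cO:=\bigcup_{y\in\omega}B(y,3\eps),\qquad p:=-i\hb\nabla_x .
$$
Let $H_\omega$ be the operator $-\tfrac12\hb^2\Delta$ in $\Omega$ with the Dirichlet condition. Functions on $\Omega$ are extended by zero. For a density operator $R^{in}$ on $L^2(\bR^d)$, put
$$
U(t):=e^{-itH_\omega/\hb}\one_\Omega,\qquad R(t):=U(t)R^{in}U(t)^* .
$$
We assume that, for some $M\ge1$,
\begin{equation}\label{hyp}
\text{the law of $|p|$ in the state $R^{in}$ has a density bounded by }M\one_{[1,2]} .
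\end{equation}

The plane wave $e^{ik\theta\cdot x}$, $\theta\in\bS^{d-1}$, falling on the unit hard sphere produces a scattered wave asymptotic to $r^{(1-d)/2}e^{ikr}\mathcal A_k(\theta,\theta')$ at the point $r\theta'$. The cross section $\sigma_k:=|\mathcal A_k|^2$ depends only on $k$ and $\theta\cdot\theta'$. The collision operator is
$$
Q_kb(\theta):=\int_{\bS^{d-1}}\sigma_k(\theta,\theta')\big(b(\theta')-b(\theta)\big)d\theta' .
$$
On functions of $p$, it acts on the direction $\hat p:=p/|p|$.

We test the state against the observables
$$
A(\xi,b):=e^{i\xi\cdot x/2}\,b(p)\,e^{i\xi\cdot x/2},\qquad\|A(\xi,b)\|\le\|b\|_\infty .
$$
This is the Weyl quantization of $e^{i\xi\cdot x}b(p)$, so that these observables determine the Wigner function. On such a symbol, the dual linear Boltzmann equation reads
\begin{equation}\label{boltz}
\partial_tb_t=i\xi\cdot p\,b_t+|p|\,Q_{\eps|p|/\hb}\,b_t,\qquad b_0=b .
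\end{equation}
Its solution satisfies $\|b_t\|_\infty\le\|b\|_\infty$.

\begin{Thm}\label{main}
There exist $c,C>0$ and an integer $m$, depending only on $d$, with the following property. Let $0<\hb\le\eps\le1$ and let $R^{in}$ satisfy \eqref{hyp}. Then, for all $\xi\in\bR^d$, $b\in C^m_b(\bR^d)$ and $0\le t\le\eps^{-c}$,
$$
\Big|\bE\Tr\big(A(\xi,b)R(t)\big)-\Tr\big(A(\xi,b_t)R^{in}\big)\Big|\le CM(1+|\xi|)\|b\|_{C^m}\,\eps^c .
$$
\end{Thm}

\begin{Rmk}
Hypothesis \eqref{hyp} allows pure states. An example is the wave function whose momentum representation is $\alpha(p)e^{i\Phi(p)/\hb}$, with $\Phi$ real and $\alpha$ bounded and supported in $1\le|p|\le2$. The hypothesis excludes states with an asymptotically sharp speed, such as a single coherent state. The theorem concerns the average over the obstacles, and the exponent $c$ given by the proof is small.
\end{Rmk}

The only quantitative information on the exact dynamics that we need is the following bound, proved in Section \ref{proofapriori}. Observe that $\cO$ occupies a fraction $O(\eps)$ of space.

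\begin{Prop}\label{apriori}
Under hypothesis \eqref{hyp}, for every $t\in\bR$,
$$
\bE\Tr\big(\one_\cO R(t)\big)\le CM\eps .
$$
\end{Prop}

We close this section with two classical results on scattering by one sphere.

\smallskip
(S1) Let $\mathsf R(k)=(-\Delta-k^2)^{-1}$, $\operatorname{Im}k>0$, either in $\bR^d$ or outside the unit ball with the Dirichlet condition, and let $\chi\in C_c^\infty(\bR^d)$. For some $c_0>0$, the operator $\chi\mathsf R(k)\chi$ continues holomorphically to $\{\re k>\frac14,\ |\operatorname{Im}k|<c_0\}$. There its norm from $L^2$ to $H^j$ is $O(|k|^{j-1})$ for $j=0,1$. This is the non-trapping estimate \cite{V,DZ}.

\smallskip
(S2) As $k\to\infty$, $\sigma_k$ converges locally uniformly on $\{\theta\ne\theta'\}$ to the cross section of specular reflection \cite{M,MT},
$$
\sigma_\infty(\theta,\theta')=2^{1-d}\big(\tfrac12|\theta-\theta'|\big)^{3-d}.
$$

\smallskip
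These facts imply, for $k,k'\ge\frac12$,
\begin{equation}\label{sigma}
\int\sigma_k\,d\theta'\le C,\qquad\int|\sigma_k-\sigma_{k'}|\,d\theta'\le C|k-k'|,\qquad\sup_{\theta\cdot\theta'\le0}\sigma_k\le C .
\end{equation}
Indeed, $\mathcal A_k(\theta,\theta')$ is a constant multiple of $k^{(d-3)/2}\hat g_k(k\theta')$, where
$$
g_k=[\Delta,\tilde\chi]\mathsf R(k)[\Delta,\chi]e^{ik\theta\cdot x}
$$
and $\chi,\tilde\chi$ are nested cutoffs equal to $1$ near the ball. By (S1) and Cauchy's estimate, $\|g_k\|+\|\partial_kg_k\|\le Ck$. The trace theorem gives $\|\hat g(k\cdot)\|_{L^2(\bS^{d-1})}\le Ck^{(1-d)/2}\|g\|$ for $g$ supported in a fixed ball. Thus $\mathcal A_k$ and $\partial_k\mathcal A_k$ are bounded in $L^2(d\theta')$, which proves the first two bounds. The third follows from (S2) and continuity.

\section{Application to the classical Lorentz equation}\label{classical}

The collision operator associated with $\sigma_\infty$ is
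$$
Q_\infty b(\theta)=\int_{\bS^{d-1}}(\theta\cdot n)_+\big(b(\theta-2(\theta\cdot n)n)-b(\theta)\big)dn .
$$

\begin{Thm}\label{thmclassical}
Consider any sequence with $\eps\to0$ and $\hb/\eps\to0$. Assume that the states $R^{in}$ satisfy \eqref{hyp} with a fixed $M$, and that their Wigner functions converge in $\cD'(\bR^{2d})$ to a probability measure $F^{in}$. Then, for each $t\ge0$, the Wigner function of $\bE R(t)$ converges in $\cD'(\bR^{2d})$ to the solution $F(t)$ of
$$
\partial_tF+p\cdot\nabla_xF=|p|\,Q_\infty F,\qquad F(0)=F^{in}.
$$
\end{Thm}

The quantum cross section keeps a diffraction peak in the forward direction as $k\to\infty$. This peak does not change the velocity, which is why it leaves no trace in the limit.

\begin{proof}
For a Lipschitz function $b$ on the sphere, the region $|\theta-\theta'|\le\eta$ contributes $O(\eta\operatorname{Lip}b)$ to $Q_kb$, by \eqref{sigma}. Together with (S2), this shows that $Q_kb\to Q_\infty b$ uniformly, and uniformly over bounded sets of Lipschitz functions.

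Write $a\in C_c^\infty(\bR^{2d})$ as $\int e^{i\xi\cdot x}b^\xi(p)d\xi$. Let $b^\xi_t$ solve \eqref{boltz}, and let $\bar b^\xi_t$ solve the same equation with $Q_\infty$. Since $Q_\infty$ commutes with rotations, $\bar b_t^\xi$ is smooth for $p\neq0$. By Duhamel's formula, $b_t^\xi-\bar b_t^\xi\to0$ uniformly on $\frac12\le|p|\le3$. For fixed $\xi$ and small $\hb$, only these momenta contribute to $\Tr(A(\xi,\cdot)R^{in})$.

Theorem \ref{main} and dominated convergence in $\xi$ now show that the Wigner function of $\bE R(t)$, tested against $a$, converges to $\int a_t\,dF^{in}$, where $a_t=\int e^{i\xi\cdot x}\bar b_t^\xi\,d\xi$. By duality, this is $\int a\,dF(t)$.
\end{proof}

\section{The case of diffusive times}\label{diffusive}

Let $-\gamma_l(k)$ be the eigenvalue of $Q_k$ on the spherical harmonics of degree $l$. For $l=1,2$ it is continuous and nonzero on $[\frac12,\infty]$, so that $\gamma_1$ and $\gamma_2$ are bounded above and below by positive constants. Set
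$$
D(s):=\frac{s}{d\,\gamma_1(\eps s/\hb)},\qquad D_\infty(s):=\frac{s}{d\,\gamma_1(\infty)}=\frac{(d+1)s}{4d\,|B^{d-1}|},
$$
where $|B^{d-1}|$ is the volume of the unit ball of $\bR^{d-1}$.

\begin{Thm}\label{thmheat}
Under the assumptions of Theorem \ref{main}, for $|\xi|\le1$ and $0\le t\le\eps^{-c}$,
$$
\Big|\bE\Tr\big(e^{i\xi\cdot x}R(t)\big)-\Tr\big(A(\xi,e^{-tD(|p|)|\xi|^2})R^{in}\big)\Big|\le C\big(M\eps^c+|\xi|+t|\xi|^3\big).
$$
\end{Thm}

\begin{proof}
For $p=s\theta$ with $\frac12\le s\le3$, the function
$$
e^{-tD(s)|\xi|^2}\Big(1+\frac{i\xi\cdot\theta}{\gamma_1}-\frac{(\xi\cdot\theta)^2-|\xi|^2/d}{\gamma_1\gamma_2}\Big)
$$
satisfies the differential equation in \eqref{boltz} up to $O(|\xi|^3)$. Hence the solution with $b=1$ is $e^{-tD|\xi|^2}+O(|\xi|+t|\xi|^3)$. Apply Theorem \ref{main}.
\end{proof}

Replacing $\xi$ by $\xi/L$ and using L\'evy's continuity theorem gives the following.

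\begin{Cor}
Let $\eps\to0$, $\hb/\eps\to0$ and $L\to\infty$ with $L^2\eps^c\to0$. Assume \eqref{hyp} with a fixed $M$. Assume also that, in the state $R^{in}$, $x/L\to0$ in probability and the law of $|p|$ converges to $\pi$. Then, for each $\tau>0$, the law of $x/L$ in $\bE R(L^2\tau)$ converges weakly to
$$
\int\frac{e^{-|x|^2/(4\tau D_\infty(s))}}{(4\boldsymbol\pi\tau D_\infty(s))^{d/2}}\,\pi(ds),
$$
the mixture of centred Gaussian laws of covariance $2\tau D_\infty(s)I$.
\end{Cor}

\section{Proof of Theorem \ref{main}}\label{proofmain}

We may assume that $\eps$ is small. Constants depend only on $d$. Set
$$
T:=\eps^{-2c},\qquad\Lambda:=\eps^{-1/4}.
$$
A quantity is called \emph{negligible} if it is $O(T^C\eps^{1/8})$, and is then denoted by $O_*$. A function is called \emph{tame} if its derivatives, up to a sufficiently large order depending only on $d$, are $O(T^C)$. The exponents $C$ below do not depend on $c$. We choose $c$ so small that every negligible quantity in the proof is $O(T^{-300})$.

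Fix a speed $s\in[1,2]$ and put
$$
\cL:=\frac{i}{2\hb}(|p|^2-s^2),\qquad G_\zeta:=(\zeta+\cL)^{-1},\qquad\Pi:=\one(|\cL|\le\Lambda).
$$
Here $\re\zeta>0$, and $G_0$ denotes the outgoing limit $\zeta\downarrow0$. Write $\sigma:=\sigma_{\eps s/\hb}$. On functions $a(x,\theta)$ define
$$
\cK a:=s\int\sigma(\theta,\theta')a(x,\theta')d\theta',\qquad\nu:=\cK1\le C,\qquad\cP_\zeta:=\cK(\zeta+\nu-s\theta\cdot\nabla_x)^{-1},
$$
and let $\cG:=s\theta\cdot\nabla_x+\cK-\nu$ be the Boltzmann generator at speed $s$.

Fix $\kappa\in C_c^\infty((0,\infty);[0,1])$ equal to $1$ on $[\frac12,3]$. Let $\Op(a)$ be the Weyl quantization of $a(x,\hat p)\kappa(|p|)$. The standard semiclassical calculus \cite{Z} gives, for tame $a$ and $a'$,
\begin{equation}\label{calculus}
\begin{gathered}
\|\Op(a)\|\le\sup|a|+O_*,\qquad\|[\cL,\Op(a)]\|\le CT^C,\\
\|(\Op(a)\Op(a')-\Op(aa'))\Pi\|=O_* .
\end{gathered}
\end{equation}

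The theorem will follow from the existence of an approximate resolvent.

\begin{Thm}\label{approx}
There is $\Sigma\in\bC$, with $|\Sigma|\le C$ and $2\re\Sigma=\nu$, such that the following holds. Let $\psi=\one(|\cL|\le T)\psi$. For $z=T^{-1}+i\tau$ with $|\tau|\le2T^4$, there are random functions $f(z)\in\operatorname{Ran}\Pi$, $u(z)\in D(H_\omega)$, $r_0(z)$ and $r_1(z)$ with these properties.

(i) One has $(z+\cL)u=\psi+r_0+r_1$ in $\Omega$, the function $r_1$ is supported in $\cO$, and
$$
\bE\big(\|u-f\|^2+\|r_0\|^2+\eps\|r_1\|^2\big)\le CT^{-70}\|\psi\|^2,\qquad\bE\|\one_\cO u\|^2\le C\eps T^3\|\psi\|^2 .
$$

(ii) If $a=e^{i\xi\cdot x}\beta(\theta)$ is tame and $|\beta|\le1$, then
$$
\bE\la f(z),\Op(a)f(z')\ra=\sum_{n\ge0}\big\la G_{z+\Sigma}\psi,\Op(\cP_{\bar z+z'}^na)G_{z'+\Sigma}\psi\big\ra+O(T^{-70})\|\psi\|^2 .
$$
\end{Thm}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\|b\|_{C^m}\le1$ and $|\xi|\le T^{1/2}$, since the estimate is trivial for larger $\xi$. We show that the error is $O(MT^{-1/2})$ for $0\le t\le T$.

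\smallskip
\emph{Step 1: thin energy shells.} Cut $[1,2]$ into intervals of length $\hb T/2$, the last one possibly shorter, and let $P_j$ be the corresponding spectral projections of $|p|$. By stationarity of $\omega$, the operator $\bE[U(t)^*A(\xi,b)U(t)]$ has the form $A(\xi,\tilde b)$ with $|\tilde b|\le1$. Any such operator translates momentum by $\hb\xi$. Its blocks between different shells therefore involve only speeds within $\hb|\xi|$ of an endpoint. These speeds have probability $O(M|\xi|/T)$.

We may thus replace $R^{in}$, in both terms of the estimate, by
$$
\sum_jP_jR^{in}P_j=\sum_\alpha|\psi_\alpha\ra\la\psi_\alpha| .
$$
This state still satisfies \eqref{hyp}, and each $\psi_\alpha$ satisfies the hypothesis of Theorem \ref{approx} for some speed $s_\alpha$. We drop the index $\alpha$: in the rest of this proof, squared norms and scalar products are summed over $\alpha$. With $\psi(t):=e^{its^2/2\hb}U(t)\psi$, we have $\|\psi\|=1$ and, by Proposition \ref{apriori},
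\begin{equation}\label{near}
\bE\|\one_\cO\psi(t)\|^2\le CM\eps .
\end{equation}

\smallskip
\emph{Step 2: stability.} The function $u_*(z):=\int_0^\infty e^{-zt}\psi(t)dt$ belongs to $D(H_\omega)$ and solves $(z+\cL)u_*=\psi$ in $\Omega$. By \eqref{near}, $\bE\|\one_\cO u_*\|^2\le CM\eps T^2$. Since $\cL$ is skew-adjoint on $D(H_\omega)$,
$$
T^{-1}\|u-u_*\|^2=\re\la u-u_*,r_0+r_1\ra\le\|u-u_*\|\,\|r_0\|+\|\one_\cO(u-u_*)\|\,\|r_1\| .
$$
In the last product, the factors $\eps^{1/2}$ and $\eps^{-1/2}$ cancel. Theorem \ref{approx}(i) gives
\begin{equation}\label{stab}
\bE\|f(z)-u_*(z)\|^2\le CMT^{-30}.
\end{equation}

\smallskip
\emph{Step 3: back to the time variable.} Let $1-\Theta$ be the indicator function of $\bigcup_{y\in\omega}B(y,1.3\,\eps)$, convolved with a fixed radial mollifier scaled to have support in $B(0,\eps/10)$. Then $\Theta$ vanishes near the obstacles, equals $1$ outside $\cO$, and satisfies $|\partial^\alpha\Theta|\le C\eps^{-|\alpha|}$. We have
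\begin{equation}\label{comm}
[\cL,\Theta]=\nabla\Theta\cdot p-\tfrac{i\hb}2\Delta\Theta,
\end{equation}
whose coefficients are $O(1/\eps)$. Hence
$$
\Big|\frac d{dt}\la\psi(t),\Theta\psi\ra\Big|\le T+\frac C\eps\|\one_\cO\psi(t)\|\big(\|\one_\cO\psi\|+\|\one_\cO p\psi\|\big).
$$
By \eqref{near}, the expectation of the right hand side is $O(MT)$. Therefore
\begin{equation}\label{short}
\bE\|\psi(t)-\psi\|^2\le C(\eps+MTt),\qquad t\ge0 .
\end{equation}
This proves the theorem for $t\le T^{-2}$. By unitarity it also bounds $\bE\|\psi(t)-\psi(t')\|^2$ by $C(\eps+MT|t-t'|)$.

Let now $T^{-2}\le t\le T$. Take $\vartheta\in C_c^\infty((-2,2))$ with $\vartheta(0)=1$. For a function $h$ of $z=T^{-1}+i\tau$, write
$$
\check h(t):=\frac1{2\pi}\int e^{zt}\vartheta(\tau/T^4)h(z)\,d\tau .
$$
Then $\check u_*(t)=\int_0^\infty\phi(t-t')e^{(t-t')/T}\psi(t')dt'$, where $\int\phi=1$ and $|\phi(t)|\le CT^4\la T^4t\ra^{-10}$. From \eqref{short} and \eqref{stab} we obtain
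\begin{equation}\label{close}
\bE\|\psi(t)-\check f(t)\|^2\le CMT^{-3}.
\end{equation}
Similarly, let $f_0(z):=G_{z+\Sigma}\psi$. Since $|\Sigma+\cL|\le CT$ on the spectrum of $\psi$,
\begin{equation}\label{free}
\big\|\check f_0(t')-\one_{t'\ge0}\,e^{-t'(\Sigma+\cL)}\psi\big\|\le C\big(T^{-3}\one_{t'\ge0}+\la T^4t'\ra^{-9}\big),\qquad t'\le T .
\end{equation}

\smallskip
\emph{Step 4: identification.} Let $a:=e^{i\xi\cdot x}b(s\theta)$. On $\operatorname{Ran}\Pi$, the operators $A(\xi,b)$ and $\Op(a)$ differ by a negligible amount. Moreover
$$
\sum_{n\ge1}\cP_\zeta^n=\cK(\zeta-\cG)^{-1}=\int_0^\infty e^{-\zeta t'}\cK e^{t'\cG}dt' .
$$
Integrate Theorem \ref{approx}(ii) in $z$ and $z'$. Up to $O(T^{-60})$, the quantity $\bE\la\check f(t),\Op(a)\check f(t)\ra$ equals
$$
\la\check f_0(t),\Op(a)\check f_0(t)\ra+\int_0^\infty\big\la\check f_0(t-t'),\Op(\cK e^{t'\cG}a)\check f_0(t-t')\big\ra\,dt' .
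$$
Insert \eqref{free}, which costs $O(T^{-2})$. The free evolution transports Weyl symbols exactly, $2\re\Sigma=\nu$, and $|p-s\hat p|=O(\hb T)$ for the momenta involved. With $\cG_0:=s\theta\cdot\nabla_x-\nu$, the last expression is therefore
$$
\Big\la\psi,\Op\Big(e^{t\cG_0}a+\int_0^te^{(t-t')\cG_0}\cK e^{t'\cG}a\,dt'\Big)\psi\Big\ra=\la\psi,\Op(e^{t\cG}a)\psi\ra,
$$
up to $O(T^{-2})$.

For these momenta, $\eps|p|/\hb-\eps s/\hb=O(\eps T)$. By \eqref{sigma} and Duhamel's formula, $\Op(e^{t\cG}a)$ can be replaced by $A(\xi,b_t)$ with a negligible error. Together with \eqref{close}, this proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{approx}}\label{proofapprox}

We take $\|\psi\|=1$. For a ball $B$ write $\|h\|_B^2:=\int_B(|h|^2+|\hb\nabla h|^2)$, and let $\|h\|_+$ be the same norm on $\bR^d$. Fubini's theorem gives, for fixed $R$,
\begin{equation}\label{fubini}
\rho\int\|h\|_{B(y,R\eps)}^2\,dy=C_R\,\eps\|h\|_+^2 .
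\end{equation}

\subsection*{The free resolvent}

The following bounds are of Agmon--H\"ormander type \cite{AH}. Put $\Pi':=\one(|\cL|\le\Lambda/2)$.

\begin{Lem}\label{lemfree}
Let $\re\zeta>0$ and $|\zeta|\le\Lambda$. Let $B,B'$ be any balls, of radii $r,r'\ge\eps$, and let $g$ be supported in $B$. Then
\begin{gather}
\|G_\zeta g\|_{B'}\le C\sqrt{rr'}\|g\|,\qquad\|(G_\zeta-G_0)g\|_B\le Cr^2|\zeta|\,\|g\|,\label{res1}\\
\|G_\zeta g\|_+^2\le\frac{Cr}{\re\zeta}\|g\|^2,\qquad\|\Pi h\|_B^2\le Cr\Lambda\|h\|^2.\label{res2}
\end{gather}
If $|\zeta|\le\Lambda/4$, then also
\begin{equation}\label{res3}
\|(1-\Pi')G_\zeta g\|_+^2\le Cr\Lambda^{-1}\|g\|^2 .
\end{equation}
\end{Lem}

\begin{proof}
Away from the sphere $|p|=s$, the multipliers $G_\zeta$ and $pG_\zeta$ are $O(\hb)$. Near the sphere, use a smooth partition of unity such that, on each piece, some $|p_j|$ is bounded below. After a Fourier transform in the other variables, $G_\zeta$ is then a one-dimensional resolvent in $x_j$ with a bounded kernel. It maps $L^1_{x_j}L^2$ to $L^\infty_{x_j}L^2$, and smooth compactly supported multipliers are bounded on these spaces. This gives the first bound in \eqref{res1}.

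The second bound follows from the first if $r|\zeta|$ is bounded below. Otherwise it follows from (S1) and Cauchy's estimate, after scaling $B$ to the unit ball.

Next, $\re\zeta\,\|G_\zeta g\|^2=\re\la G_\zeta g,g\ra\le Cr\|g\|^2$ and $\|pG_\zeta g\|\le C\|G_\zeta g\|+C\hb\|g\|$. This gives the first bound in \eqref{res2}. The two remaining bounds follow from the case $\zeta=\Lambda$, by duality and the pointwise inequalities $\Pi\le C\Lambda|G_\Lambda|$ and $(1-\Pi')|G_\zeta|\le C|G_\Lambda|$.
\end{proof}

\subsection*{One obstacle}

Let $\chi_1$ be the indicator function of $B(0,1.3\,\eps)$, mollified as in the definition of $\Theta$. Let $\chi_2$ be a radial cutoff at scale $\eps$, equal to $1$ on $B(0,2\eps)$ and supported in $B(0,3\eps)$. Let $\mathcal R$ be the outgoing inverse of $\cL$ outside $B(0,\eps)$, with the Dirichlet condition. Define the source and near field operators
$$
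S:=-[\cL,\chi_2]\mathcal R[\cL,\chi_1],\qquad N:=\chi_2\mathcal R[\cL,\chi_1].
$$
A subscript $y$ denotes translation to the centre $y$. By (S1), $\mathcal R$ has local norm $O(\eps)$, and the commutators are $O(1/\eps)$ as in \eqref{comm}. Hence
\begin{equation}\label{SN}
\eps\|Sh\|+\|Nh\|_+\le C\|h\|_{B(0,2\eps)},\qquad\rho\int\|S_yh\|^2dy\le C\eps^{-1}\|h\|_+^2 .
\end{equation}
No negative power of $\hb$ appears. Direct computation and uniqueness of outgoing solutions give
\begin{equation}\label{glue}
\cL N=[\cL,\chi_1]-S\ \text{ outside the obstacle},\qquad G_0S=(1-\chi_2)\mathcal R[\cL,\chi_1].
\end{equation}
In particular, $G_0Sh$ vanishes on $B(0,2\eps)$.

Let $e_q:=e^{iq\cdot x/\hb}$. If $q=s\theta$, the solution of the scattering problem for $e_q$ is $(1-\chi_1)e_q+\mathcal R[\cL,\chi_1]e_q$. Thus $G_0Se_q$ is the scattered wave outside $B(0,3\eps)$. Put $\cD:=G_0+G_0^*=2\pi\hb\,\delta(\frac12|p|^2-\frac12s^2)\ge0$. The form $\la g,\cD g\ra$ is the flux radiated by $G_0g$. Resolving this flux by direction gives, for bounded $\beta$,
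\begin{equation}\label{flux}
\rho\la Se_q,\beta(\hat p)\cD Se_q\ra=\cK\beta(\theta).
\end{equation}

The operator $-\rho\int S_y\,dy$ is the Fourier multiplier $\mathsf m(q):=-\rho\la e_q,Se_q\ra$. It is radial. For bounded $q$ it is bounded and has Lipschitz constant $O(\eps/\hb)$, by \eqref{SN}. We define $\Sigma:=\mathsf m(s\theta)$, so that
\begin{equation}\label{mean}
\|(\mathsf m(p)-\Sigma)\Pi\|\le C\eps\Lambda .
\end{equation}
The function $h=e_q+G_0Se_q$ solves $\cL h=Se_q$. It carries no net flux through large spheres, since it coincides there with the solution of the scattering problem. Hence $\re\la h,Se_q\ra=0$. By \eqref{flux}, this is the optical theorem $2\re\Sigma=\nu$.

From now on $G:=G_{z+\Sigma}$, $G':=G_{z'+\Sigma}$ and $\zeta:=\bar z+z'$. For $h\in\operatorname{Ran}\Pi$, \eqref{SN} and Lemma \ref{lemfree} give
\begin{equation}\label{wave}
\rho\int\|GS_yh\|_+^2dy\le CT\|h\|^2,\qquad\rho\int\|(1-\Pi')GS_yh\|_+^2dy\le C\Lambda^{-1}\|h\|^2 .
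\end{equation}

The next lemma says that one collision, averaged over the position of the obstacle, acts on observables as one step of a random flight.

\begin{Lem}\label{lemstep}
Let $a_y(x,\theta)$ be tame in $(x,\theta,y)$, and let $h,h'\in\operatorname{Ran}\Pi$. Then
$$
\rho\int\la GS_yh,\Op(a_y)G'S_yh'\ra\,dy=\la h,\Op(\cP_\zeta a)h'\ra+O_*\|h\|\|h'\|,
$$
where the definition of $\cP_\zeta$ is extended by
$$
\cP_\zeta a(x,\theta):=s\int_{\bS^{d-1}}\int_0^\infty\sigma(\theta,\theta')e^{-(\zeta+\nu)t}a_x(x+st\theta',\theta')\,dt\,d\theta' .
$$
\end{Lem}

\begin{proof}
Let $A_y$ be the Weyl quantization of the tame symbol
$$
a_y^\sharp(x,p):=\kappa(|p|)\int_0^\infty e^{-(\zeta+\nu)t}a_y(x+tp,\hat p)\,dt .
$$
Then $(\zeta+\nu)A_y-[\cL,A_y]=\Op(a_y)$. Since $2\re\Sigma=\nu$, this means that
$$
G^*\Op(a_y)G'=A_yG'+G^*A_y .
$$

Let $g,g'$ be supported in $B(y,3\eps)$, and put $b_y(p):=a_y^\sharp(y,p)$. In the variable $X=(x-y)/\eps$ the semiclassical parameter is $\hb/\eps\le1$, and $a_y^\sharp-b_y$ is $\eps X$ times a tame symbol. The weighted Calder\'on--Vaillancourt theorem gives
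$$
\|\la X\ra^3(A_y-b_y(p))g\|\le C\eps T^C\|g\|,\qquad\|\la X\ra^3b_y(p)g\|\le CT^C\|g\|,
$$
and the same bounds for the adjoints. Sum \eqref{res1} over the balls of radii $2^j\eps$ around $y$. This allows us to replace first $A_y$ by $b_y(p)$, and then $G$ and $G'$ by $G_0$:
$$
\la Gg,\Op(a_y)G'g'\ra=\la g,b_y(p)\cD g'\ra+O(\eps^2T^C)\|g\|\|g'\| .
$$
For $g=S_yh$ and $g'=S_yh'$, the integral of the error is negligible by \eqref{SN}.

Expand $b_y(s\theta)=\sum_jc_j(y)\mathcal Y_j(\theta)$ in spherical harmonics. By tameness, the series converges fast enough for all the errors below to be summed. By \eqref{SN},
$$
\|c_j(y)S_yh'-S_y(c_jh')\|\le C\|\nabla c_j\|_\infty\|h'\|_{B(y,2\eps)} .
$$
The form $\cD$ is $O(\eps)$ on functions supported in $B(y,3\eps)$. So we may replace $c_j(y)S_yh'$ by $S_y(c_jh')$, at a total cost $O(\eps T^C)\|h\|\|h'\|$.

The operator $\rho\int S_y^*\mathcal Y_j(\hat p)\cD S_y\,dy$ is a Fourier multiplier. For bounded momenta its Lipschitz constant is at most $C\|\mathcal Y_j\|_\infty\eps/\hb$, and by \eqref{flux} it equals $\cK\mathcal Y_j$ on the sphere of radius $s$. Since $h\in\operatorname{Ran}\Pi$, we obtain $\sum_j\la h,(\cK\mathcal Y_j)(\hat p)\,c_j(x)h'\ra$ up to a negligible error. Finally, $\cK\mathcal Y_j$ is a bounded multiple of $\mathcal Y_j$, and $\sum_jc_j\cK\mathcal Y_j=\cP_\zeta a$. Changing to the Weyl ordering costs $O(\hb T^C)$.
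\end{proof}

\subsection*{The multiple scattering field}

We use the Fock representation of a Poisson process \cite{La,LP}. A square integrable random function $F$ corresponds to kernels $F_n(Y)$, indexed by sets $Y$ of $n$ points, with
$$
\bE\|F\|^2=\sum_n\int\|F_n(Y)\|^2d_nY,\qquad d_nY:=\frac{\rho^n}{n!}dy_1\cdots dy_n .
$$
We need three standard facts.
\begin{itemize}
\item The difference $D_yF(\omega):=F(\omega\cup y)-F(\omega)$ has kernels $F_{n+1}(Y\cup y)$.
\item The compensated sum $\sum_{y\in\omega}F_y(\omega\setminus y)-\rho\int F_y(\omega)dy$ has kernels $\sum_{y\in Y}(F_y)_{n-1}(Y\setminus y)$.
\item Mecke's formula $\bE\sum_{y\in\omega}h(y,\omega)=\rho\int\bE h(y,\omega\cup y)dy$ holds, as does its analogue for pairs of distinct points.
\end{itemize}
Norms and scalar products of kernels written without the argument $Y$ include the integration against $d_nY$.

Set $n_0:=\lfloor T^2\rfloor$ and $\delta:=T^{-200}$. Choose tame functions $\chi'(v,\theta)$ and $\chi''(v,v')$, with values in $[0,1]$, as follows. The first equals $1$ if $v\in[0,T^2]\theta$, and vanishes if $v$ is at distance at least $\delta$ from this segment. The second vanishes if $\dist(v',[0,v])\le3\delta$, and equals $1$ if $\dist(v',[0,v])\ge4\delta$. For $\#Y<n_0$, the symbol
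$$
\chi_{Y,y}(x,\theta):=\chi'(x-y,\theta)\prod_{y'\in Y}\chi''(x-y,y'-y)
$$
is tame in all its variables. It states that the particle comes from $y$ and has passed near no point of $Y$ on the way.

The last obstacle is then determined by $(x,\theta)$:
\begin{equation}\label{disjoint}
\chi_{Y\setminus y,y}\,\chi_{Y\setminus y',y'}=0\qquad\text{for distinct }y,y'\in Y .
\end{equation}
Indeed, suppose that $y$ and $y'$ are within $\delta$ of $x-t\theta$ and $x-t'\theta$ respectively, with $0\le t\le t'$. Then $y$ is within $2\delta$ of the segment $[y',x]$.

Put $f_0:=v_0:=G\psi$ and, for $1\le n\le n_0$,
\begin{gather*}
w(Y;y):=GS_yf_{n-1}(Y)\qquad(\#Y=n-1),\\
v_n(Y):=\sum_{y\in Y}w(Y\setminus y;y),\qquad f_n(Y):=\sum_{y\in Y}\Pi\Op(\chi_{Y\setminus y,y})w(Y\setminus y;y)\qquad(\#Y=n).
\end{gather*}
Let $v$ be the random function with kernels $v_n$, $n\le n_0$, and $f$ the one with kernels $f_n$, $n<n_0$. Primes refer to the same objects at $z'$. The formula for compensated sums gives
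\begin{equation}\label{outer}
(z+\cL)v=\psi+\sum_{y\in\omega}S_yf(\omega\setminus y)+r,\qquad r:=(\mathsf m(p)-\Sigma)f-\Sigma(v-f).
\end{equation}

We compare these kernels with a random flight. Given $(x,\theta)$, put $y_1:=x$, $\theta_0:=\theta$ and $y_{j+1}:=y_j+st_j\theta_j$. Define
$$
d\mu_n^\zeta:=\prod_{j=1}^ns\sigma(\theta_{j-1},\theta_j)e^{-(\zeta+\nu)t_j}d\theta_jdt_j,\qquad X_n:=\prod_{j=1}^n\chi_{\{y_1,\dots,y_{j-1}\},y_j}(y_{j+1},\theta_j).
$$
The measure $\mu_n:=|\mu_n^\zeta|=\mu_n^{2/T}$ has mass $(\nu/(\nu+2/T))^n\le e^{-n/CT}$.

\begin{Lem}\label{lemchain}
For $n\le n_0$ one has $\|f_n\|^2\le T^2e^{-n/CT}$. If $a_Y(x,\theta)$ is tame in all its variables, then
$$
\la f_n,\Op(a_Y)f_n'\ra=\la f_0,\Op(a^{(n)})f_0'\ra+O_*,
$$
where $a^{(n)}$ is the tame symbol
$$
a^{(n)}(x,\theta):=\int X_n^2\,a_{\{y_1,\dots,y_n\}}(y_{n+1},\theta_n)\,d\mu_n^\zeta .
$$
\end{Lem}

\begin{proof}
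The spectral sets of $i\cL$ defining $\Pi'$ and $1-\Pi$ are at distance $\Lambda/2$. By \eqref{calculus}, $\|(1-\Pi)\Op(\chi_{Y,y})\Pi'\|\le CT^C/\Lambda$. Together with \eqref{wave}, this shows that omitting $\Pi$ from the definition of $f_n$ changes it by $O_*\|f_{n-1}\|$.

Expand the scalar product into $n^2$ terms, according to the last obstacle on each side. By \eqref{disjoint}, \eqref{calculus} and \eqref{wave}, the terms with different last obstacles are negligible. The $n$ other terms are equal. Lemma \ref{lemstep}, applied for each $Y$, gives
\begin{equation}\label{recursion}
\la f_n,\Op(a_Y)f_n'\ra=\big\la f_{n-1},\Op\big(\cP_\zeta(\chi_{Y,y}^2a_{Y\cup y})\big)f_{n-1}'\big\ra+O_*\|f_{n-1}\|\|f_{n-1}'\| .
\end{equation}
For $a=1$ and $z=z'$ we get $\|f_n\|^2\le(\frac{\nu}{\nu+2/T}+O_*)\|f_{n-1}\|^2$. Since $\|f_0\|\le T$, the first assertion follows.

To iterate \eqref{recursion}, we check that the successive symbols are tame with one and the same exponent. Each of them is an integral, against some $\mu_l^\zeta$, of $a$ times a product of at most $2n_0^2$ factors $\chi'$ and $\chi''$. Locally write $\theta=g(\theta)e$, with $e$ fixed and $g(\theta)$ a rotation depending smoothly on $\theta$, and substitute $\theta_j=g(\theta)\tilde\theta_j$. The measure then no longer depends on $\theta$, so $\sigma$ is never differentiated. On the support of the integrand the path has length at most $2n_0T^2$. A derivative of fixed order thus produces $O(T^C)$ terms. In each of them a bounded number of factors is differentiated, and the other cutoffs are at most $1$. This proves tameness, and the errors of the at most $n_0$ steps add up to a negligible quantity.
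\end{proof}

Let $\cB_n$ be the set of paths such that $st_j>T^2$ for some $j\le n$, or
\begin{equation}\label{bad}
\dist(y_i,\,y_j+\bR_+\theta_j)\le8\delta\qquad\text{for some }i<j\le n .
\end{equation}
Outside $\cB_n$ we have $X_n=1$.

\begin{Lem}\label{lembad}
For $n\le n_0$ one has $\mu_n(\cB_n)\le CT^{-93}$.
\end{Lem}

\begin{proof}
Under $\mu_n$, the directions have the sub-Markov kernel $s\sigma/(\nu+2/T)$. Independently of them, the $t_j$ are independent exponential variables of parameter $\nu+2/T\le C$. Long flights contribute at most $ne^{-T}$.

Fix $i<j$ in \eqref{bad}, and recall that $y_j-y_i=s\sum_{i\le l<j}t_l\theta_l$. Suppose that one of these $\theta_l$ has a component of size at least $\sqrt\delta$ orthogonal to $\theta_j$. Given all the other variables, $t_l$ is then confined to an interval of length $C\sqrt\delta$.

Otherwise each $\theta_l$ is within $C\sqrt\delta$ of $\pm\theta_j$. If all the signs are $+$, projection on $\theta_j$ shows that $t_i\le C\delta$. If not, two consecutive directions satisfy $|\theta_l+\theta_{l+1}|\le C\sqrt\delta$. By the last bound in \eqref{sigma}, this has weight at most $CnT\sqrt\delta$.

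Summing over $i$ and $j$ gives $Cn^3T\sqrt\delta\le CT^{-93}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}(ii)]
Sum Lemma \ref{lemchain} over $n<n_0$. Replacing $X_n$ by $1$ turns $a^{(n)}$ into $\cP_\zeta^na$, which is tame by the same rotation argument. By Lemma \ref{lembad} and \eqref{calculus}, the total cost is $O(n_0T^2T^{-93})$. The terms $n\ge n_0$ of the series contribute $O(T^3e^{-T/C})$.
\end{proof}

\subsection*{What the cutoffs have removed}

The following quantity measures the waves which return to an obstacle already visited:
$$
\cE:=\sum_{n\le n_0}\int\sum_{\substack{y,y'\in Y\\y\ne y'}}\|w(Y\setminus y';y')\|_{B(y,9\eps)}^2\,d_nY .
$$

\begin{Lem}\label{lemsmall}
One has $\bE\|f\|_+^2\le CT^3$, $\bE\|v-f\|_+^2\le CT^{-80}$ and $\cE\le C\eps T^{-80}$.
\end{Lem}

\begin{proof}
The first bound follows from Lemma \ref{lemchain}. That lemma and \eqref{wave} also give $\|v_{n_0}\|_+^2\le CT^5e^{-T/C}$. By the second bound in \eqref{wave}, gradients in the norms below cost only a constant factor and a negligible error. We take $z'=z$.

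By the Cauchy--Schwarz inequality, for $1\le n<n_0$,
$$
\|v_n-f_n\|_+^2\le Cn\int\rho\int\big\|\Op(1-\chi_{Y,y})w(Y;y)\big\|^2dy\,d_{n-1}Y+O_* .
$$
Apply Lemma \ref{lemstep} to $(1-\chi_{Y,y})^2$, and then Lemma \ref{lemchain}. The right hand side is at most $CnT^2\sup\mu_n(\cB_n)+O_*$. Summation over $n$ proves the second bound.

For the third, write
$$
\cE=\sum_n\int\sum_{y\in Y}\rho\int\|w(Y;y')\|_{B(y,9\eps)}^2dy'\,d_{n-1}Y .
$$
Let $\varphi$ be a smooth cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

Suppose first that $|y-y'|\le3\delta$. By \eqref{res1} and \eqref{SN}, the norm in the integrand is at most $C\|f_{n-1}(Y)\|_{B(y',2\eps)}$. The integral over these $y'$ is therefore at most $C\eps\|f_{n-1}(Y)\|^2_{B(y,4\delta)}$. Apply Lemma \ref{lemchain} to $\sum_{y\in Y}\varphi((x-y)/4\delta)^2$. A flight ends in a given ball of radius $8\delta$ with weight $O(\delta)$. So this part contributes at most $C\eps(nT^2\delta+O_*)$ for each $n$.

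Suppose next that $|y-y'|>3\delta$. Then $w=w(Y;y')$ solves $(z+\Sigma+\cL)w=0$ in $B(y,\delta)$. With $\varphi_1:=\varphi(2(x-y)/\delta)$ we have $\varphi_1w=G[\cL,\varphi_1]w$, and \eqref{res1} gives
$$
\|w\|_{B(y,9\eps)}^2\le C\frac\eps\delta\|w\|_{B(y,\delta)}^2 .
$$
Apply Lemma \ref{lemstep} to $\sum_{y\in Y}\varphi((x-y)/\delta)^2$, and then Lemma \ref{lemchain}. The last flight spends a time $O(\delta)$ in $B(y,2\delta)$, and no time at all unless \eqref{bad} holds. This cancels the factor $1/\delta$. So this part contributes at most $C\eps(nT^2\sup\mu_n(\cB_n)+O_*)$ for each $n$.

Lemma \ref{lembad} and summation over $n$ conclude the proof.
\end{proof}

\subsection*{The boundary condition}

\begin{proof}[Proof of Theorem \ref{approx}(i)]
We first collect the local bounds that will be needed. Separate, in the kernels of $D_yv$, the term in which $y$ is the last obstacle. This gives $D_yv=GS_yf+e_y$, where, by the Cauchy--Schwarz inequality,
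\begin{equation}\label{ey}
\rho\int\bE\|e_y\|_{B(y,9\eps)}^2dy\le n_0\cE .
\end{equation}
By \eqref{res1}, \eqref{SN} and Lemma \ref{lemsmall}, it follows that
\begin{equation}\label{Dv}
\rho\int\bE\|D_yv\|_{B(y,9\eps)}^2dy\le C\eps T^3 .
\end{equation}
On $B(y,2\eps)$ we have $GS_yf=(G-G_0)S_yf$ by \eqref{glue}. Mecke's formula, \eqref{fubini}, \eqref{res1} and \eqref{ey} therefore give
\begin{equation}\label{incident}
\begin{aligned}
\bE\sum_{y\in\omega}\|v(\omega)-f(\omega\setminus y)\|_{B(y,2\eps)}^2&=\rho\int\bE\|v-f+D_yv\|_{B(y,2\eps)}^2dy\\
&\le C\eps T^{-78}.
\end{aligned}
\end{equation}

Write $y\sim y'$ if $0<|y-y'|\le6\eps$. We claim that
\begin{equation}\label{pairs}
\bE\sum_{\substack{y,y'\in\omega\\y\sim y'}}\Big(\|v(\omega)\|_{B(y,3\eps)}^2+\|f(\omega\setminus y)\|_{B(y,3\eps)}^2\Big)\le C\eps T^{-74}.
\end{equation}
By Mecke's formula for pairs, we must integrate the squared local norms of $v$, $f$, $D_yv$, $D_{y'}v$, $D_{y'}f$ and $D_yD_{y'}v$ against $\rho^2\one_{y\sim y'}dy\,dy'$.

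For the first five functions, one of the two points can be integrated freely, after enlarging the ball to radius $9\eps$. This gives a factor $O(\eps)$. The remaining integral is $O(\eps T^3)$ for the first four, by \eqref{fubini} and \eqref{Dv}. For $D_{y'}f$, which lies in $\operatorname{Ran}\Pi$, it is at most $C\eps\Lambda n_0\bE\|f\|^2$ by \eqref{res2}. These five contributions are thus $\eps O_*$.

The last contribution equals
$$
\sum_n\int\sum_{y\sim y'\in Y}\|v_n(Y)\|^2_{B(y,3\eps)}d_nY .
$$
For each term $w(Y\setminus y'';y'')$ of $v_n(Y)$, one of the points $y,y'$ differs from $y''$, and $B(y,3\eps)$ lies in the ball of radius $9\eps$ around that point. The contribution is therefore at most $n_0^3\cE$. This proves \eqref{pairs}.

Call $y\in\omega$ \emph{isolated} if there is no $y'\in\omega$ with $y\sim y'$. Define
$$
u:=\Theta v+\sum_{y\text{ isolated}}N_yf(\omega\setminus y).
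$$
This function satisfies the Dirichlet condition on $\partial\Omega$. By Mecke's formula, \eqref{fubini}, \eqref{SN} and \eqref{Dv},
$$
\bE\|\one_\cO u\|^2+\bE\|u-v\|^2\le C\eps T^3 .
$$
With Lemma \ref{lemsmall}, this gives the required bounds on $\one_\cO u$ and on $u-f$.

Near an isolated point $y$, one has $\Theta=1-\chi_{1,y}$, and $\Theta=1$ on the support of $S_yf$. By \eqref{outer} and \eqref{glue}, the sources $S_yf(\omega\setminus y)$ of the isolated points cancel. We obtain $(z+\cL)u=\psi+r_0+r_1$ in $\Omega$, with
$$
r_0:=(\Theta-1)\psi+\Theta r
$$
and
\begin{align*}
r_1:={}&\sum_{y\text{ isolated}}\Big([\cL,\chi_{1,y}]\big(f(\omega\setminus y)-v\big)+zN_yf(\omega\setminus y)\Big)\\
&+\Theta\sum_{y\text{ not isolated}}S_yf(\omega\setminus y)+\one_{\cO'}[\cL,\Theta]v .
\end{align*}
Here $\cO'$ is the union of the balls $B(y,2\eps)$ over the points which are not isolated. The function $r_1$ is supported in $\cO$.

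By \eqref{mean} and Lemma \ref{lemsmall}, $\bE\|r_0\|^2\le CT^{-80}$. The terms in the first line of $r_1$ have disjoint supports. By \eqref{incident} and \eqref{SN}, this line has mean squared norm $O(\eps^{-1}T^{-78})$. Two sources $S_yf$ and $S_{y'}f$ can overlap only if $y\sim y'$. So the mean squared norm of the second line is at most $C\eps^{-2}$ times the left hand side of \eqref{pairs}. Hence $\eps\,\bE\|r_1\|^2\le CT^{-74}$.

Finally, almost surely $u\in H_0^1(\Omega)$ and $\Delta u\in L^2(\Omega)$, so that $u\in D(H_\omega)$.
\end{proof}

\section{Proof of Proposition \ref{apriori}}\label{proofapriori}

Let $H_0:=\frac12|p|^2$. We first compare the two heat semigroups. Let $\mathsf B$ be a standard Brownian motion, with expectation $\mathsf E$. By the Feynman--Kac formula,
$$
(e^{-H_0}-e^{-H_\omega})h(x)=\mathsf E\big[h(x+\hb\mathsf B_1)\,\one(x+\hb\mathsf B_{[0,1]}\not\subset\Omega)\big].
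$$
Given $\mathsf B$, the event in this formula has probability at most $C\rho(\eps+\hb\sup_{[0,1]}|\mathsf B|)^d$. Jensen's inequality and $\hb\le\eps$ give
\begin{equation}\label{heat}
\bE\|(e^{-H_0}-e^{-H_\omega})h\|^2\le C\eps\|h\|^2 .
\end{equation}

Next put $J:=\one_\cO U(t)e^{-H_\omega}$. The law of $\omega$ is invariant under translations and rotations. Hence $\bE[J^*J]$ is a nonnegative radial Fourier multiplier $j(|p|)$. Let $I$ be the unit cube, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. Tiling space by translates of $I$ and using stationarity, we have
$$
(2\pi\hb)^{-d}\int j(|q|)\,dq=\bE\|J\one_I\|_2^2=\bE\|\one_IJ\|_2^2=\bE\int_I\one_\cO(x)\,e^{-2H_\omega}(x,x)\,dx .
$$
The time variable has disappeared. The Dirichlet heat kernel is bounded by the free one, which is $O(\hb^{-d})$ on the diagonal, and a given point lies in $\cO$ with probability $O(\eps)$. Therefore $\int j(|q|)dq\le C\eps$.

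Write $R^{in}=\sum_\alpha|\psi_\alpha\ra\la\psi_\alpha|$ and $h_\alpha:=e^{H_0}\psi_\alpha$. By \eqref{hyp}, $\sum_\alpha\|h_\alpha\|^2\le e^4$. By \eqref{heat} and \eqref{hyp} again,
\begin{align*}
\bE\Tr(\one_\cO R(t))&=\sum_\alpha\bE\|\one_\cO U(t)e^{-H_0}h_\alpha\|^2\le2\sum_\alpha\la h_\alpha,j(|p|)h_\alpha\ra+C\eps\\
&\le CM\int_1^2j(s)\,ds+C\eps\le CM\eps .
\end{align*}
This proves Proposition \ref{apriori}, and completes the proof of Theorem \ref{main}. \qed

\end{document}
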